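\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfR}{\mathsf{R}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\tV}{\widetilde{V}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Res}{Res}
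\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\begin{document}

\title{Moments of ordinary Artin--Schreier $L$-functions via specialisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the central values of the $L$-functions of ordinary Artin--Schreier covers of the projective line, over a fixed finite field $\F_q$ of odd characteristic $p$. For every $k$, we prove the asymptotic formula for the $2k$-th moment given by the recipe of Conrey, Farmer, Keating, Rubinstein and Snaith, with a power saving, as soon as $q$ is large in terms of $p$ and $k$. The formula follows from a vanishing theorem for the twisted cohomology of the space of ordinary covers. We first prove this vanishing for Kummer covers of degree $2p$ in characteristic zero, and then carry it to characteristic $p$ by bounding the nearby cycles of a wildly ramified degeneration.
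\end{abstract}

\maketitle

\section{Introduction}

Artin--Schreier covers are the curves $y^p-y=\varphi(t)$, where $\varphi$ is a rational function over a field of characteristic $p$. They are the simplest wildly ramified covers of the line, and they are ordinary when all the poles of $\varphi$ are simple.

In this article, $p$ is odd and $q$ is a fixed power of $p$. We denote by $\Ord_n$ the variety of rational functions with exactly $n$ poles on $\PP^1$, all of them simple. It has dimension $2n+1$. Fix a non-trivial character $\psi$ of $\F_p$. For $\varphi\in\Ord_n(\F_q)$ and a place $P$ of $\F_q(t)$, set $\chi_\varphi(P)=0$ if $P$ is a pole and $\chi_\varphi(P)=\psi(\Tr_{\kappa(P)/\F_p}\varphi(P))$ otherwise. By Weil's theorem,
\begin{align*}
L(s,\varphi)=\prod_P\big(1-\chi_\varphi(P)|P|^{-s}\big)^{-1}=\det\big(1-q^{1/2-s}\Theta_\varphi\big)
\end{align*}
for a unitary matrix $\Theta_\varphi$ of size $2n-2$.

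The zeros of these $L$-functions have been studied by Bucur, David, Feigon and Lal\'in \cite{BDFL} and by Entin and Pirani \cite{EP}, whose results point to unitary symmetry. The conjectures of Keating and Snaith \cite{KS} and of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} then predict that the $2k$-th moment of $|L(\tfrac12,\varphi)|$ is asymptotic to a polynomial of degree $k^2$ in $n$. Florea, Jones and Lal\'in \cite{FJL} have computed moments of Artin--Schreier $L$-functions for fixed $q$, including the second absolute moment when $\varphi$ ranges over polynomials. As far as we know, no absolute moment beyond the second has been computed in the ordinary family.

Our main result proves the prediction for every $k$, provided that the field is large enough.

\begin{theorem}\label{main}
Let $q$ be a power of an odd prime $p$ and let $k\geq1$. There is an explicit polynomial $Q_k$ of degree $k^2$, which depends on $q$, such that
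\begin{align*}
\frac{1}{\#\Ord_n(\F_q)}\sum_{\varphi\in\Ord_n(\F_q)}|L(\tfrac12,\varphi)|^{2k}=Q_k(2n-2)+O_{q,k}\Big(\big(2^{240k}q^{-1/(1280pk)}\big)^n\Big).
\end{align*}
In particular, the error term decays exponentially in $n$ if $q>2^{307200\,pk^2}$.
\end{theorem}

This is made precise in Theorem \ref{shifted}, which also allows shifts and twists by the root number. We do not assume that $p$ is large in terms of $k$. When $p\leq k$, the polynomial $Q_k$ contains additional terms, because the root number is always a $p$-th root of unity. We have not optimised the constants, and we obtain no asymptotic formula for small $q$.

Sawin \cite{Sawin} explained how formulas of this kind follow from the vanishing of cohomology with coefficients in representations of the monodromy group. Recently, Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} obtained all moments of quadratic $L$-functions for large odd $q$ from the homology of braid groups. Their family is tamely ramified, so its cohomology can be computed over $\C$. There is no such direct comparison for $\Ord_n$, and most of this paper is devoted to finding a replacement.

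Let $V$ be the lisse sheaf on $\Ord_n$ whose Frobenius at $\varphi$ is $q^{1/2}\Theta_\varphi$. For a weight $\lambda=(\lambda_1\geq\dots\geq\lambda_N)\in\Z^N$, we write $V_\lambda$ for the result of applying the irreducible representation of $\GL_N$ of highest weight $\lambda$ to a local system $V$ of rank $N$. We define the \textbf{length} $l(\lambda)$ and a linear function $\nu$ by
\begin{align*}
l(\lambda)=\min_{c\in p\Z}\#\{i:\lambda_i\neq c\},\qquad\qquad \nu(L)=\frac{L}{16p}-1 .
\end{align*}

\begin{theorem}\label{mainvan}
For every $n\geq2$ and every weight $\lambda\in\Z^{2n-2}$, we have $H_c^{4n+2-i}(\Ord_{n,\overline{\F}_p},V_\lambda)=0$ for $i<\nu(l(\lambda))$.
\end{theorem}

We first prove the analogous statement for coloured braid groups (Section \ref{seczero}). The proof uses the Koszul complex of Ellenberg, Venkatesh and Westerland \cite{EVW}, its interpretation by Randal-Williams \cite{RW}, and the idea from \cite{MPPRW} of comparing braid groups with their images in linear groups. Related vanishing theorems for braided vector spaces are due to Ellenberg and Shusterman \cite{ES} and Ma \cite{Ma}.

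We then lift Artin--Schreier covers to Kummer covers following Sekiguchi, Oort and Suwa \cite{SOS} (Section \ref{secp}). We twist this lift by a quadratic character which is trivial in characteristic $p$, but which removes the vanishing cycles that would appear when two poles collide. The remaining nearby cycles are built from sheaves of the same kind for fewer poles (Section \ref{secnearby}), and this allows us to argue by induction (Section \ref{secproof}). Theorem \ref{mainvan} is deduced in Section \ref{secfamily} and Theorem \ref{main} in Section \ref{secmoments}.

\section{Kummer covers in characteristic zero}\label{seczero}

Fix $\theta\in\C$ such that $-\theta$ has order $p$. Let $\Conf_{a,b}(X)$ be the space of configurations of $a$ red and $b$ blue distinct points of $X$, and let $B_{a,b}=\pi_1(\Conf_{a,b}(\C))$. A configuration determines a local system of rank one on its complement, with monodromy $\theta$ at the red points and $\theta^{-1}$ at the blue points. We trivialise it at a base point near infinity. The first cohomology of its direct image on $\PP^1$ is then a representation $V$ of $B_{a,b}$. In this section, we will prove the following:

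\begin{theorem}\label{braid}
We have $H_i(B_{a,b},V_\lambda)=0$ for $i<\nu(l(\lambda))$.
\end{theorem}

We will often use a consequence of the interlacing rule. If the weight $\mu$ occurs in the restriction of $\lambda$ from $\GL_N$ to $\GL_{N'}$, then for every integer $c$,
\begin{align}\label{branch}
\#\{i:\lambda_i\neq c\}\leq\#\{i:\mu_i\neq c\}+2(N-N'),\qquad\text{so}\qquad l(\mu)\geq l(\lambda)-2(N-N').
\end{align}

\subsection{The coloured Burau representation}
Let $n=a+b$ and list the monodromies as $t_1,\dots,t_n$. A $1$-cocycle on the fundamental group of the complement is determined by its values $z_1,\dots,z_n$ on the standard loops. The generator $\sigma_i$ of the braid group exchanges $t_i$ and $t_{i+1}$, and acts on the space $\tV=\C^n$ of cocycles by
\begin{align*}
(z_i,z_{i+1})\longmapsto\big((1-t_{i+1})z_i+t_iz_{i+1},\ z_i\big).
\end{align*}
It respects the vector $\bv=(1-t_i)_i$ and the linear form $\bu(z)=\sum_it_1\cdots t_{i-1}z_i$, and the full twist acts as $t_1\cdots t_n+\bv\otimes\bu$. We say that $(a,b)$ is \textbf{degenerate} if $\bu(\bv)=1-t_1\cdots t_n$ vanishes. In that case $V=\ker\bu/\C\bv$. Otherwise, $V=\ker\bu$ and $\tV=V\oplus\C\bv$.

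If the red points are listed first, $B_{a,b}$ is generated by the $\sigma_i$ with $i\neq a$ and, when both colours occur, by $\sigma_a^2$. The former are pseudo-reflections of order $p$ and the latter is a transvection. The $i$-th generator has the form $1+\rho_i\otimes\xi_i$, where $\rho_i=t_ie_i-e_{i+1}$ and $\xi_i$ is a non-zero multiple of $(1-t_{i+1})z_i-(1-t_i)z_{i+1}$. The $\rho_i$ span $\ker\bu$, the common kernel of the $\xi_i$ is $\C\bv$, and $\xi_i(\rho_{i\pm1})\neq0$. Therefore,
\begin{align}\label{stable}
\text{a $B_{a,b}$-stable subspace of $\tV$ either lies in $\C\bv$ or contains $\ker\bu$.}
\end{align}
In particular, $V$ is irreducible or zero, and every $V_\lambda$ is semisimple.

\begin{lemma}\label{closure}
If $n\geq2p+1$, the Zariski closure $H$ of $B_{a,b}$ in $\GL(\tV)$ consists of all $\gamma$ that fix $\bv$ and $\bu$ and satisfy $(\det\gamma)^p=1$.
\end{lemma}

\begin{proof}
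The determinant maps $H$ onto $\mu_p$, so we only need to find $H^\circ$.

Suppose first that $(a,b)$ is not degenerate and $n\geq2p$. Then $H^\circ$ contains a transvection, namely the full twist on two strands of different colours or on $2p$ strands of the same colour. The group $H$ permutes the $H^\circ$-isotypic components of $V$ transitively. A pseudo-reflection that moves one of them has determinant $-1$, so there is only one, and the transvection forces it to be irreducible. An irreducible semisimple Lie subalgebra of $\mathfrak{gl}(V)$ which is normalised by a pseudo-reflection of determinant different from $\pm1$ is $\mathfrak{sl}(V)$ \cite[Theorem 1.4]{KatzESDE}. Hence $H^\circ=\SL(V)$.

If $(a,b)$ is degenerate, the first $n-1$ points are not, so $H^\circ$ contains the corresponding group $\SL(V')$, and $\tV=V'\oplus\C^2$ under this group. The Lie algebra of the stabiliser of $\bv$ and $\bu$ in $\SL(\tV)$ is
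\begin{align*}
\mathfrak{sl}(V')\oplus(\bv\otimes V'^\vee)\oplus(V'\otimes\bu)\oplus\C(\bv\otimes\bu),
\end{align*}
and the Lie algebra $\mathfrak h$ of $H$ is a sum of some of these four non-isomorphic modules. If the second were missing, $\mathfrak h\cdot\ker\bu=V'$ would be $H$-stable. If the third were missing, $\{z:\mathfrak hz\subseteq\C\bv\}=\C^2$ would be $H$-stable. Both contradict \eqref{stable}, and the bracket of these two summands is the fourth.
\end{proof}

The $\SL_n$-orbit of $(\bv,\bu)$ consists of the pairs of a non-zero vector and a non-zero form with prescribed pairing. Its ring of functions is the direct sum of the spaces of harmonic polynomials of each bidegree, whose highest weights are $(s,0,\dots,0,-t)$. By Frobenius reciprocity, for $n\geq2p+1$ the coinvariants of $B_{a,b}$ on $\tV_\lambda$ vanish unless
\begin{align}\label{coinv}
\lambda=(c+s,c,\dots,c,c-t)\qquad\text{with } c\in p\Z\text{ and }s,t\geq0.
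\end{align}
In that case they have dimension one, and the invariant functional is the evaluation of harmonic polynomials at $(\bv,\bu)$. We call $c$ the \textbf{level} of $\lambda$.

\subsection{The homology of the Koszul complex}
Fix $r\geq1$ and let $\sfS$ be the direct sum of a red and a blue copy of $\bigwedge\C^r$. The formula for $\sigma_i$ makes $\sfS$ a braided vector space with an action of $\GL_r$. By skew Howe duality,
\begin{align*}
\textstyle(\bigwedge\C^r)^{\otimes n}=\bigwedge(\tV\otimes\C^r)=\bigoplus_\lambda\tV_\lambda\otimes M_\lambda ,
\end{align*}
where $r\geq\lambda_1\geq\dots\geq\lambda_n\geq0$, and $M_\lambda$ is the representation of $\GL_r$ whose highest weight is the conjugate partition $\lambda'$. By Shapiro's lemma, the multiplicity space of $M_\lambda$ in $H_i(B_n,\sfS^{\otimes n})$ is $\bigoplus_{a+b=n}H_i(B_{a,b},\tV_\lambda)$.

Let $\sfR=\bigoplus_n(\sfS^{\otimes n})_{B_n}$ be the algebra of coinvariants. We refer to $n$ as the \textbf{size}. The Koszul complex $\sfK$ has terms $\sfK_d=\sfS^{\otimes d}\otimes\sfR$, and its differential is induced by $\sum_{i=1}^d(-1)^{d-i}\sigma_{d-1}\cdots\sigma_i$.

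\begin{lemma}\label{koszul}
For $d\geq1$, the group $H_d(\sfK)$ vanishes in size $n\geq4d+2p+7$.
\end{lemma}

\begin{proof}
As in \cite{EVW}, right multiplication by any $e\in\sfS$ is zero on $H_*(\sfK)$. Indeed, for $x\in\sfK_d$ of size $m$, the element $\eta(x)=\sigma_1^{-1}\cdots\sigma_m^{-1}(x\otimes e)$ of $\sfK_{d+1}$ is well defined, and $\partial\eta(x)-\eta(\partial x)=(-1)^dxe$.

In sizes at least $2p+1$, \eqref{coinv} decomposes $\sfR$ according to the level as $\bigoplus_c\sfR^c$. Let $e$ be a highest weight vector of $\bigwedge^c\C^r$, in either colour. By \eqref{branch}, right multiplication by $e$ preserves $\sfR^c$, and we claim that it is injective there. Its kernel is stable under a Borel subgroup, so it suffices to test a highest weight vector, say of type $M_\mu$ and size $m$. Tensoring with $e$ embeds $\tV_\mu$ in $\tV_{\mu^+}$, where $\mu^+$ has one more entry equal to $c$. After twisting by $\det^{-c}$, this is the inclusion of the harmonic polynomials in the first $m$ pairs of variables. Evaluation at $(\bv,\bu)$ in size $m+1$ restricts to evaluation at $(\bv,\bu)$ in size $m$, which proves the claim.

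Now suppose that $M_\lambda$ occurs in the part of $\sfK_d$ with colours $(a,b)$, where $a+b=n$ and, say, $a\geq b$. By \eqref{branch} and \eqref{coinv}, at least $n-2d-2$ entries of $\lambda$ are equal to some $c\in p\Z$. Let $\lambda^-$ be obtained by deleting one of them, and take $e$ red. For $j\in\{d-1,d\}$, multiplication by $e$ maps the highest weight vectors of type $M_{\lambda^-}$ and colours $(a-1,b)$ in $\sfK_j$ to those of type $M_\lambda$ and colours $(a,b)$. As $n>4d+5$, only the level $c$ contributes to either side, so this map is injective.

We check that both sides have the same dimension. As $a>d$, the same colourings of $\sfS^{\otimes j}$ appear on both sides. The highest weights $\alpha$ that occur in $\sfR^c$ on the first side become $\alpha+\omega_c$ on the second, where $\omega_c$ is the weight of $e$. For any representation $X$, the multiplicity of the highest weight $\alpha+\beta$ in the tensor product of $X$ and the irreducible representation of highest weight $\alpha$ is
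\begin{align*}
\dim\{x\in X_\beta:E_i^{\alpha_i-\alpha_{i+1}+1}x=0\text{ for }1\leq i<r\},
\end{align*}
where the $E_i$ are the simple raising operators \cite{PRV}. Adding $\omega_c$ can only change the condition with $i=c$. That condition is empty, because $E_c^{d+1}=0$ on $\sfS^{\otimes j}$ and $\alpha_c-\alpha_{c+1}\geq n-d-3\geq d$.

Hence every highest weight cycle of type $M_\lambda$ in $\sfK_d$ is a cycle multiplied by $e$, and so it is a boundary.
\end{proof}

\begin{proposition}\label{unreduced}
If $H_i(B_{a,b},\tV_\lambda)\neq0$, then $l(\lambda)\leq(4p+28)i+2p$. In particular, $i\geq\nu(l(\lambda))$.
\end{proposition}

\begin{proof}
Since $(\det\tV)^p$ is trivial, we may assume that the entries of $\lambda$ lie in $[0,r]$ for some $r$. The Fox--Neuwirth complexes that compute the groups $H_*(B_n,\sfS^{\otimes n})$ form a differential graded algebra $\sfA$, which is the cobar construction on the dual of a quantum shuffle algebra \cite{ETW}. It is $\GL_r$-equivariant, $H_0(\sfA)=\sfR$, and the standard resolution of $\C$ over a cobar construction gives $\operatorname{Tor}^{\sfA}_d(\C,\sfR)=H_d(\sfK)$.

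The truncations of $\sfA$ give a spectral sequence with $E^2_{d,j}=\operatorname{Tor}_d^{\sfA}(H_j(\sfA),\sfR)$, which converges to $\sfR$ in degree zero. For $i\geq1$, the term $E^2_{0,i}=H_i(\sfA)$ is therefore killed by the terms $E^2_{d,i-d+1}$ with $d\geq2$. Filtering $H_{i-d+1}(\sfA)$ by size, we see that every constituent of $H_i(\sfA)$ occurs, with the same size, in $H_{i-d+1}(\sfA)\otimes H_d(\sfK)$ for some $d\geq2$. By Lemma \ref{koszul}, the second factor has size at most $4d+2p+6\leq(2p+14)(d-1)$.

By induction on $i$, the representation $M_\lambda$ occurs in $\sfR_{n-w}\otimes\sfS^{\otimes w}$ for some $w\leq(2p+14)i$. If $n-w\geq2p+1$, then $l(\lambda)\leq2w+2$ by \eqref{branch} and \eqref{coinv}. Otherwise, $l(\lambda)\leq n\leq w+2p$.
\end{proof}

\subsection{Punctures and collisions}
Let $\Sigma\subset\C$ be finite, and join its points to infinity by disjoint rays. We stratify $\Conf_{a,b}(\C\setminus\Sigma)$ by the number $j$ of points on the rays. Each component of a stratum is homeomorphic to some $\mathbb{R}^j\times\Conf_{a',b'}(\C)$ with $a'+b'=a+b-j$. By Poincar\'e duality, for any local system $\mathcal M$,
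\begin{align}\label{slit}
H_i(\Conf_{a,b}(\C\setminus\Sigma),\mathcal M)=0\quad\text{if}\quad H_{i-j}(B_{a',b'},\mathcal M)=0\text{ on every stratum.}
\end{align}
The restriction of $V$ to $B_{a',b'}$ has semisimplification $V'\oplus\C^\delta$, where $V'$ is the representation attached to $(a',b')$. Thus every constituent of $V_\lambda$ is a summand of some $V'_\mu$ with $l(\mu)\geq l(\lambda)-2\delta$. If $(a,b)$ is degenerate, $\delta$ is at most the number of points removed, and $\delta=0$ if only one point is removed.

\begin{proof}[Proof of Theorem \ref{braid}]
If $(a,b)$ is not degenerate, $V_\lambda$ is a summand of $\tV_{\lambda^+}$, where $\lambda^+$ is obtained by repeating an entry of $\lambda$, and we apply Proposition \ref{unreduced}. If it is degenerate, marking a point, say a red one, gives a finite covering $\C\times\Conf_{a-1,b}(\C^\times)\rightarrow\Conf_{a,b}(\C)$. On the strata in \eqref{slit} we have $\delta\leq2j$. As $\nu(L-4j)+j\geq\nu(L)$, the result follows by induction on $a+b$.
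\end{proof}

We identify $\Conf_{m,m}(\C)$ with the space of pairs $(g,h)$ of monic polynomials of degree $m$ such that $gh$ is separable. Let $\jmath$ be its inclusion in the space $Y_m$ of coprime pairs such that $gh$ has at least $2m-1$ distinct roots.

\begin{corollary}\label{charzero}
Let $\mathcal E$ be either the constant sheaf or the extension by zero of a Kummer sheaf of $g(0)/h(0)$. Then $H_c^{4m-i}(Y_m,\jmath_*V_\lambda\otimes\mathcal E)=0$ for $i<\nu(l(\lambda))$.
\end{corollary}

\begin{proof}
The sheaf $\mathcal E$ is trivial on the strata of \eqref{slit}, if we take $0\in\Sigma$ in the second case. On $\Conf_{m,m}(\C)$, the claim follows from Theorem \ref{braid}, since $\delta\leq j$. Each of the two divisors in the complement is fibred over the position of the double root, which we add to $\Sigma$. On the strata of a fibre, $\jmath_*V_\lambda$ is a subrepresentation of $V_\lambda$ and $\delta\leq j+2$. These divisors therefore contribute to $H_c^{4m-i}$ only if $i\geq2+j+\nu(l(\lambda)-2j-4)\geq\nu(l(\lambda))$.
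\end{proof}

\section{Artin--Schreier covers over fields of characteristic \texorpdfstring{$p$}{p}}\label{secp}

Let $\F=\overline{\F}_p$, let $\calO=W(\F)[\zeta_p]$ and let $\varpi=\zeta_p-1$. All sheaves have coefficients in $\Ql$, for a prime $\ell\neq p$.

Let $W_n\cong\A^{2n}_\calO$ be the space of pairs $w=(h,f)$, where $h$ is monic of degree $n$ and $\deg f<n$, and set $g=h+\varpi^pf$. The polynomial
\begin{align*}
\wp(y)=\frac{(1+\varpi y)^p-1}{\varpi^p}\in\calO[y]
\end{align*}
is monic and reduces to $y^p-y$. The equation $\wp(y)=f/h$ defines a $\Z/p\Z$-torsor on the complement of $gh=0$ in $\PP^1\times W_n$, whose generic fibre is $z^p=g/h$ \cite{SOS}. Let $\calL^\psi_w$ be the sheaf of rank one attached to this torsor and to $\psi$. We let $\calL_w$ be the tensor product of $\calL_w^\psi$ with the \emph{quadratic} Kummer sheaf of $g/h$, extended by zero to $\PP^1\times W_n$. In characteristic zero, this is the sheaf of Section \ref{seczero}. In characteristic $p$ we have $g=h$, and it is the Artin--Schreier sheaf of $f/h$.

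Let $U_n\subset W_n$ be the open set where $\disc(h)\disc(g)\Res(h,f)$ is invertible. Its generic fibre is $\Conf_{n,n}$, and its special fibre consists of the functions in $\Ord_n$ that vanish at infinity. On all of $U_n$, the sum of $1+\mathrm{Swan}_x(\calL_w)$ over the distinct roots $x$ of $gh$ is equal to $2n$. By the theorem of Deligne and Laumon \cite[Th\'eor\`eme 2.1.1]{Laumon}, this constancy implies that $\calL_w$ is universally locally acyclic over $U_n$. Hence $V=R^1\pi_*\calL_w$ is lisse on $U_n$, where $\pi$ denotes the projection along $\PP^1$.

Multiplying the polynomials $h$ and the polynomials $g$ defines a \textbf{product}
\begin{align*}
W_a\times W_b\longrightarrow W_{a+b},\qquad w_1w_2=(h_1h_2,\ h_1f_2+h_2f_1+\varpi^pf_1f_2),
\end{align*}
and $\calL_{w_1w_2}=\calL_{w_1}\otimes\calL_{w_2}$. Its Jacobian determinant is $\pm\Res(h_1,h_2)\Res(g_1,g_2)$, so it is \'etale at the points of the special fibre where $h_1$ and $h_2$ are coprime. The group $\Gm$ acts on $W_n$ with positive weights by $s\cdot(h,f)=(s^nh(t/s),s^nf(t/s))$, compatibly with products and with the sheaves $\calL_w$.

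\subsection{Twisted families}
In the rest of this section we work over $\F$. We say that $w_0=(h_0,f_0)$ is \textbf{reduced} if $h_0$ and $f_0$ are coprime and no pole of $f_0/h_0$ has order divisible by $p$. Its \textbf{conductor} is $b(w_0)=\sum_x(1+\operatorname{ord}_xh_0)$, summed over the roots of $h_0$. Every $w$ defines the same Artin--Schreier class as a reduced element, whose poles are among the roots of $h$.

For a finite set $S\subset\F$, let $U_m^S\subseteq U_{m,\F}$ be the open set where $h$ has no roots in $S$. For $x\in S$, let $\varepsilon_x$ be the restriction of $\calL_w^\psi$ to $t=x$. If $m\geq1$ and $w_0$ is reduced with poles in $S$, then $V(w_0)=R^1\pi_*\calL_{w_0w}$ is lisse on $U_m^S$, of rank $b(w_0)+2m-2$. It is pure, and hence semisimple \cite[Th\'eor\`eme 3.4.1]{Deligne}. The statement that we will prove by induction is the following:

\begin{theorem}\label{twisted}
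Let $m\geq1$, let $w_0$ be reduced with poles in $S$, and let $\varepsilon$ be a tensor product of sheaves $\varepsilon_x$ with $x\in S$. Then
\begin{align*}
H_c^{4m-i}\big(U_m^S,V(w_0)_\lambda\otimes\varepsilon\big)=0\qquad\text{for } i<\nu\big(l(\lambda)-2b(w_0)\big).
\end{align*}
\end{theorem}

\subsection{A stratification of the special fibre}
We say that a root $x$ of $h$ is \textbf{good} if it is simple, $x\neq0$ and $f(x)\neq0$, and \textbf{bad} otherwise. Let $X_a\subseteq W_{m,\F}$ be the set of points with exactly $a$ bad roots, counted with multiplicity, so that $X_0=U_m^{\{0\}}$. Let $Z_a\subseteq W_{a,\F}$ be the set of points all of whose roots are bad.

\begin{lemma}\label{strata}
The set $X_0\cup\dots\cup X_a$ is open, and $Z_a$ is closed of codimension at least $a/2$. The product identifies $X_a$ with the variety of pairs $(w_1,w_2)\in Z_a\times U^{\{0\}}_{m-a}$ such that $h_1$ and $h_2$ are coprime.
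\end{lemma}

\begin{proof}
In characteristic $p$, the product adds the functions $f/h$. By partial fractions, a factorisation of $h$ into coprime factors lifts uniquely to a factorisation of $w$. The product is \'etale on the coprime pairs in $W_{a,\F}\times U^{\{0\}}_{m-a}$, and its image lies between $X_a$ and $X_0\cup\dots\cup X_a$. This proves the claims about open and closed sets. Over $X_a$, the product is \'etale and bijective, so it is an isomorphism.

Finally, we count the parameters in the position and the polar part at a bad root of multiplicity $e$. There are at most $e+1$ if $e\geq2$, and only one if $e=1$. Hence $\dim Z_a\leq3a/2$.
\end{proof}

In particular, the fibre of $X_a\rightarrow Z_a$ over $w_1$ is $U_{m-a}^{S'}$, where $S'$ consists of $0$ and the roots of $h_1$.

\section{Computing the nearby cycles along the strata}\label{secnearby}

We will use two degenerations. Each consists of a strictly henselian discrete valuation ring $R$ with residue field $\F$, and a constructible sheaf $\calF$ on the generic fibre of $W_{m,R}$.

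\begin{itemize}
\item[(A)] \textbf{Specialisation.} Here $R=\calO$ and $w_0$ is the point of $W_0$. For some $0\leq e<p$, the sheaf $\calF$ is the extension by zero of $\jmath_*V_\lambda\otimes\varepsilon_0^{\otimes e}$ from $Y_m$, as in Corollary \ref{charzero}.
\item[(B)] \textbf{Contraction.} Here $R$ is the strict henselisation of $\F[s]$ at $s=0$. Given the data of Theorem \ref{twisted}, we extend $V(w_0)_\lambda\otimes\varepsilon$ by zero to $W_{m,\F}$, and we let $\calG$ be its pullback to $W_{m,\F}\times\Gm$ under $(w,s)\mapsto s^{-1}\cdot w$. Then $\calF$ is the restriction of $\calG$. It is the sheaf attached to $s\cdot w_0$ and to the points $sx$, for $x\in S$.
\end{itemize}

In both cases, we write $b=b(w_0)$, and we let $\calK=R\Psi\calF$ be the complex of nearby cycles on $W_{m,\F}$.

\begin{proposition}\label{fibres}
Let $0\leq a<m$, let $w_1\in Z_a(\F)$, let $F=U_{m-a}^{S'}$ be the fibre of $X_a$ over $w_1$, and let $w'$ be a reduced element with the same Artin--Schreier class as $w_1$. Then each sheaf $\calH^j(\calK)|_F$ is lisse. Each of its irreducible constituents is a direct summand of a sheaf $V(w')_\mu\otimes\varepsilon'$, where $\varepsilon'$ is a tensor product of sheaves $\varepsilon_x$ with $x\in S'$, and
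\begin{align}\label{loss}
l(\mu)-2b(w')\geq l(\lambda)-2b-4a .
\end{align}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{fibres}]
Let $T$ be the strict localisation of $W_{a,R}$ at $w_1$, let $L$ be its function field, and let $\overline L$ be a separable closure. Let $\tilde w$ be the tautological point of $W_a(T)$, multiplied by $s\cdot w_0$ in case (B). As $s\cdot w_0$ specialises to a point with $f=0$ and all roots at the origin, the closed fibre of $\tilde w$ has the Artin--Schreier class of $w'$, and its roots lie in $S'$.

Choose an affine open subset of $T\times U_{m-a}$ with closed fibre $F$, and let $\Omega$ be its henselisation along $F$. It is regular and connected. The product $\Omega\rightarrow W_{m,R}$ is a limit of \'etale maps, so $\calK|_F$ can be computed on $\Omega$. There is a dense open subset $T^\circ$ of the generic fibre of $T$ such that the open set on which $\calF$ was defined as a lisse sheaf pulls back to $\Omega^\circ=\Omega\times_TT^\circ$. There, $\calF$ is the product of $\calV_\lambda$ and a sheaf of rank one, where $\calV=R^1\pi_*(\calL_{\tilde w}\otimes\calL_{w_2})$. We will show that the monodromy of $\calV$ separates into a part that comes from $T$ and a part that comes from $F$.

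\emph{Step 1: the limit of $\calV$ along $F$.} For a $T$-scheme $X$, let $\Psi_T$ be the functor that pulls back to $X_{\overline L}$, takes the derived direct image to $X$ and restricts to the closed fibre. It commutes with proper direct images and smooth pullbacks.

On $\PP^1_T$, the cone of $\calL_{\tilde w}|_{\F}\rightarrow\Psi_T\calL_{\tilde w}$ is supported on $S'$. Its stalks $\Phi_x$ fit in a triangle
\begin{align}\label{tri1}
R\Gamma(\PP^1_\F,\calL_{\tilde w})\longrightarrow R\Gamma(\PP^1_{\overline L},\calL_{\tilde w})\longrightarrow\textstyle\bigoplus_x\Phi_x .
\end{align}
If $a=b=0$ they vanish, and otherwise the middle term has no $H^2$. So they are finite-dimensional and lie in degrees at most one. Near the roots of $h_2$, the sheaf $\calL_{\tilde w}\otimes\calL_{w_2}$ is locally acyclic over $\Omega$, and hence over $T$. Near $S'$, the sheaf $\calL_{w_2}$ is lisse. We therefore obtain a triangle on $F$,
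\begin{align}\label{tri2}
R\pi_*(\calL_{\tilde w}\otimes\calL_{w_2})|_F\longrightarrow\Psi_T\calV[-1]\longrightarrow\textstyle\bigoplus_x\Phi_x\otimes\varepsilon_x .
\end{align}
As $a<m$, the first term lies in degree one, where it is an extension of $V(w')$ by a sum of sheaves $\varepsilon_x$. The middle term lies in degrees at least one. Hence $\calV_F=\Psi_T\calV$ is a lisse sheaf, and its semisimplification is the sum of $V(w')$ and some sheaves $\varepsilon_x$.

By the Grothendieck--Ogg--Shafarevich formula, the Euler characteristic of the first term of \eqref{tri2} is that of the first term of \eqref{tri1} minus $2(m-a)$, and the middle term of \eqref{tri1} has Euler characteristic $2-b-2a$. Thus $\calV_F$ has rank $b+2m-2$, which is the rank of $\calV$. For a point $z$ of $F$ with strict localisation $\Omega_{(z)}$, the scheme $\Omega_{(z)}\times_T\overline L$ is connected, and the sections of $\calV$ on it form the stalk of $\calV_F$. It follows that $\calV$ is constant on $\Omega_{(z)}\times_T\overline L$.

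\emph{Step 2: separating the monodromy.} Choose a lattice in $\calV$, and let $\overline\calV$ be its reduction modulo a power of $\ell$. For a finite Galois extension $L'/L$, the normalisation $T'$ of $T$ in $L'$ is local with residue field $\F$. The scheme $\Omega'=\Omega\times_TT'$ is normal and henselian along $F$. By Step 1, for each $z\in F$ and all large $L'$, the sheaf $\overline\calV$ extends to a lisse sheaf on a neighbourhood of $z$ in $\Omega'$. As $F$ is quasi-compact, a single $L'$ works for all $z$. Then $\overline\calV$ extends to all of $\Omega'$, with restriction to $F$ equal to the reduction of $\calV_F$.

Let $F''\rightarrow F$ be a connected Galois \'etale cover that trivialises this restriction, and lift it to $\Omega''\rightarrow\Omega$. The scheme $\Omega''\times_TT'$ is normal, connected and henselian along $F''$, and it trivialises $\overline\calV$. Passing to the limit, we find that the absolute Galois group of the function field of $\Omega$ surjects onto $\Gal(\overline L/L)\times\pi_1(F)$, and acts on $\calV$ through this quotient. The action of the second factor is $\calV_F$.

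\emph{Step 3: the constituents.} The factors of rank one in $\calF$ are multiplicative in $w$, so their monodromy also factors through this product, and $\pi_1(F)$ acts on them by a power of $\varepsilon_0$. Hence $\calF|_{\Omega^\circ}$ has a finite filtration with quotients $\mathcal B\boxtimes\mathcal A$. Here $\mathcal A$ is the lisse extension to $\Omega$ of a constituent of $(\calV_F)_\lambda$, twisted by a power of $\varepsilon_0$, and $\mathcal B$ is a representation of $\Gal(\overline L/L)$. The latter is unramified on $T^\circ$, because $\Omega\rightarrow T$ is a limit of smooth maps and has a section.

The sheaf $\calF$ is recovered from $\calF|_{\Omega^\circ}$ by extension by zero. In case (A), this is preceded by a direct image across divisors that come from $T$ and along which the monodromy is finite. These operations are exact on our filtration, and they turn $\mathcal B\boxtimes\mathcal A$ into $\mathcal B'\boxtimes\mathcal A$ for a sheaf $\mathcal B'$ on the generic fibre of $T$. By smooth base change,
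\begin{align*}
R\Psi(\mathcal B'\boxtimes\mathcal A)|_F=(R\Psi\mathcal B')_{w_1}\otimes\mathcal A|_F .
\end{align*}
So the sheaves $\calH^j(\calK)|_F$ are lisse, and their constituents are among the $\mathcal A|_F$. By Step 1, these are summands of the semisimple sheaves $V(w')_\mu\otimes\varepsilon'$, where $\mu$ occurs in the restriction of $\lambda$. The ranks of $\calV_F$ and $V(w')$ differ by $b+2a-b(w')$, so \eqref{branch} gives \eqref{loss}.
\end{proof}

The support of $\calH^j(\calK)|_{X_a}$ is therefore the preimage of a constructible subset of $Z_a$. When it is not empty, we denote its codimension in $W_{m,\F}$ by $c(a,j)$.

\begin{corollary}\label{gain}
We have $c(a,j)\geq\max(j,a/2)$. Suppose that $a=m$, or that Theorem \ref{twisted} holds for the sheaves $V(w')_\mu\otimes\varepsilon'$ above. If $H_c^{4m-i}(X_a,\calK)\neq0$, then for some $j$,
\begin{align*}
i\geq2c(a,j)-j+\nu\big(l(\lambda)-2b-4a\big).
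\end{align*}
\end{corollary}

\begin{proof}
Nearby cycles are right exact for the perverse $t$-structure \cite[4.4.2]{BBD}, which gives $c(a,j)\geq j$. The other bound is Lemma \ref{strata}.

On each fibre of $X_a\rightarrow Z_a$, the compactly supported cohomology of $\calH^j(\calK)$ vanishes above the degree $4(m-a)-\nu(l(\lambda)-2b-4a)$. For $a<m$ this follows from Proposition \ref{fibres}. For $a=m$ the fibres are points, and the value of $\nu$ is negative since $l(\lambda)\leq b+2m-2$. The support in $Z_a$ has dimension $2a-c(a,j)$, and we conclude by the Leray spectral sequence.
\end{proof}

\section{Vanishing of cohomology in characteristic \texorpdfstring{$p$}{p}}\label{secproof}

The spaces $W_m$ are not proper, and we will use the action of $\Gm$ instead. We need two cases of hyperbolic localisation, due to Braden \cite{Braden} and Richarz \cite[Theorem B and its Corollary]{Richarz}. Suppose that $\Gm$ acts with positive weights on an affine space. Over a field, the compactly supported cohomology of an equivariant complex is its costalk at the origin. Over a henselian discrete valuation ring, an equivariant complex on the generic fibre has the same compactly supported geometric cohomology as its nearby cycles.

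\subsection{The nearby cycles in codimension one}
The next lemma is the reason for the quadratic twist in the definition of $\calL_w$. Without it, the monodromy around a collision of two points of the same colour would have order $2p$.

\begin{lemma}\label{codimone}
In case (A), the sheaves $\calH^j(\calK)$ with $j>0$ are supported in codimension at least two.
\end{lemma}

\begin{proof}
Near $X_0$, the sheaf $\calF$ extends to a lisse sheaf over $\calO$. It remains to consider the generic points of the divisors $\Res(h,f)=0$, $h(0)=0$ and $\disc(h)=0$ of the special fibre. A closed subset of codimension two in the generic fibre contains none of these points in its closure, so such subsets can be ignored.

Near the first point, $\Res(h,f)=0$ is a smooth divisor over $\calO$, and $\calF$ is the extension by zero of a sheaf which is lisse on its complement over $\calO$. The ramification is tame because the divisor has generic characteristic zero, so $\calK=0$ along it \cite[Expos\'e XIII, 2.1.11]{SGA7}.

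In the other two cases, let $(\delta,\delta')$ be $(h(0),g(0))$ or $(\disc h,\disc g)$, and write $\delta'=\delta+\varpi^p\eta$. In the first case $\eta=f(0)$. In the second, $\eta$ reduces to the derivative of the discriminant at $h$ in the direction $f$. As $p$ is odd, this is non-zero when $h$ has a single double root and $f$ does not vanish there. Hence, near our point, $\eta$ is a unit and $\delta/\eta$ is a smooth map to $\PP^1_\calO$.

Pulling back $y\mapsto1/\wp(y)$ along this map gives a finite $\Z/p\Z$-cover $\widetilde W$ which is smooth over $\calO$. Its generic fibre is the Kummer cover $z^p=\delta'/\delta$. The monodromy of $V$ along $\delta\delta'=0$ has order dividing $p$, so $V$ becomes unramified in codimension one on $\widetilde W$. By purity, it extends to a lisse sheaf on $\widetilde W$. Thus $\calF$ is the generic fibre of an isotypic component of the direct image of a lisse sheaf on $\widetilde W$, and its nearby cycles lie in degree zero.
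\end{proof}

\subsection{The induction}
\begin{proof}[Proof of Theorem \ref{twisted}]
We argue by induction on $m$, so that Corollary \ref{gain} applies to all $a\geq1$.

We first treat the case where $S=\{0\}$ and $b(w_0)=0$, using (A). Let $a\geq1$. We have $2c(a,j)-j\geq c(a,j)\geq a/2$. We also have $2c(a,j)-j\geq2$, which is clear for $j=0$ and follows from Lemma \ref{codimone} for $j>0$. Since
\begin{align*}
\max(2,a/2)-\frac{4a}{16p}\geq1,
\end{align*}
we obtain $H_c^{4m-i-1}(X_a,\calK)=0$ for $i<\nu(l(\lambda))$. In the same range, $H_c^{4m-i}(W_{m,\F},\calK)=0$, by hyperbolic localisation, comparison with $\C$ and Corollary \ref{charzero}. As $\calK|_{X_0}=V_\lambda\otimes\varepsilon_0^{\otimes e}$, the exact sequence
\begin{align*}
H_c^{4m-i-1}(W_{m,\F}\setminus X_0,\calK)\longrightarrow H_c^{4m-i}(X_0,\calK)\longrightarrow H_c^{4m-i}(W_{m,\F},\calK)
\end{align*}
proves this case.

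For general $S$ and $w_0$, we use (B). By the previous case, Corollary \ref{gain} now also applies to $a=0$. As $2c(a,j)-j\geq a/2\geq4a/(16p)$, it shows that $R\Gamma_c(W_{m,\F},\calK)$ vanishes above the degree $d=4m-\nu(l(\lambda)-2b)$.

Let $u$ be the inclusion of $W_{m,\F}\times\Gm$ in $W_{m,\F}\times\A^1$. The complex $Ru_*\calG$ is equivariant for the diagonal action of $\Gm$, and its costalk at the origin is zero. Hence it has no compactly supported cohomology, and if $I$ is the inertia group of $R$,
\begin{align*}
R\Gamma_c(W_{m,\F}\times\Gm,\calG)\cong R\Gamma\big(I,R\Gamma_c(W_{m,\F},\calK)\big)[-1].
\end{align*}
Since $I$ has $\ell$-cohomological dimension one, the right-hand side vanishes above the degree $d+2$. The left-hand side is $R\Gamma_c(U_m^S,V(w_0)_\lambda\otimes\varepsilon)\otimes R\Gamma_c(\Gm,\Ql)$. As $H_c^2(\Gm,\Ql)\neq0$, its first factor vanishes above the degree $d$.
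\end{proof}

\section{The cohomology of the ordinary family}\label{secfamily}

Choose distinct points $x_0,\dots,x_n\in\PP^1(\F)$. We stratify $\Ord_{n,\F}$ by the first index $j$ such that $x_j$ is not a pole. On the $j$-th stratum, we take a coordinate in which $x_j=\infty$ and write $\varphi=\varphi(\infty)+f/h$. This identifies the stratum with $\A^1\times U_{n,j}$, where $U_{n,j}\subseteq U_{n,\F}$ is the locus on which $h$ vanishes on $S=\{x_0,\dots,x_{j-1}\}$. The sheaf $V_\lambda$ becomes the external product of $V_\lambda$ with a sheaf on $\A^1$ whose compactly supported cohomology is either zero or one-dimensional in degree two.

\begin{proof}[Proof of Theorem \ref{mainvan}]
We have to show that $H_c^{4n-i}(U_{n,j},V_\lambda)=0$ for $i<\nu(l(\lambda))$. If $j=n$, this holds because $\dim U_{n,n}=n$. Otherwise, the residues along $S$ define a map $U_{n,j}\rightarrow\Gm^j$ with fibres $U_{n-j}^S$. On each fibre, $V$ restricts to some $V(w_0)$ with $b(w_0)=2j$. Theorem \ref{twisted} then gives the vanishing for $i<2j+\nu(l(\lambda)-4j)$, which includes the required range.
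\end{proof}

\subsection{Bounding the Betti numbers}
Let $\beta(X,\calF)$ denote the sum of the dimensions of the groups $H_c^i(X,\calF)$. We will use the following case of a theorem of Katz \cite[Theorem 12]{KatzBetti}. If $X\subseteq\A^{M_1}_\F$ is defined by $M_2$ equations of degree at most three, and $\calF$ is the Artin--Schreier sheaf of a linear form, then $\beta(X,\calF)\leq3\cdot9^{M_1+M_2}$.

\begin{proposition}\label{betti}
Let $0\leq k\leq r$, and suppose that the entries of $\lambda$ lie in $[-k,r-k]$. Then $\beta(\Ord_{n,\F},V_\lambda)\ll_r2^{118rn}$.
\end{proposition}

\begin{proof}
We work on each $U_{n,j}$. The sheaf $V_\lambda$ is a summand of a tensor product of at most $2r$ exterior powers of $V$ and of its dual, which is the sheaf attached to $-f/h$. Let $V^+$ be the sheaf with stalks $H^1_c(\A^1,\calL_w)$. It is an extension of $V$ by $\Ql$, so $\bigwedge^dV^+$ is an extension of $\bigwedge^dV$ by $\bigwedge^{d-1}V$. At the cost of a factor $(2n)^{2r}$, we may therefore use exterior powers $\bigwedge^dV^+$ with $d\leq2n$.

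By the K\"unneth formula, $\bigwedge^dV^+[-d]$ is the compactly supported cohomology of the space of monic polynomials $D$ of degree $d$ coprime to $h$. The coefficients are the Artin--Schreier sheaf of the trace of $f/h$ on $\F[t]/(D)$. We encode these data by the equations
\begin{align*}
A_1h+A_2D=1,\qquad\qquad A_3h-fD'=A_4D,
\end{align*}
where $A_1,A_3$ have degree less than $d$ and $A_2,A_4$ have degree less than $n$. They have a solution exactly when $D$ and $h$ are coprime, and it is then unique. The trace is the coefficient of $t^{d-1}$ in $A_3$. The number of unknowns and equations is $4n+5d\leq14n$ for each factor.

Similarly, $U_{n,j}$ is described by the equation $A_5h+A_6h'f=1$, with $\deg A_5<2n$ and $\deg A_6<n$, and by $j$ linear conditions. This uses at most $9n$ unknowns and equations. The total is at most $37rn$, and we conclude from Katz's theorem, since $9^{37}<2^{118}$.
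\end{proof}

\section{Moments of ordinary Artin--Schreier \texorpdfstring{$L$}{L}-functions}\label{secmoments}

Let $N=2n-2$, and let $\langle\,\cdot\,\rangle$ denote the average over $\Ord_n(\F_q)$. In this section, implied constants may depend on $q$ and $r$.

For each place $P$, let $X_P$ be a random variable which is zero with probability $(|P|-1)/(|P|^2+|P|-1)$ and is otherwise uniformly distributed on the $p$-th roots of unity. We take these variables to be independent, and we extend $X$ and $\chi_\varphi$ multiplicatively to effective divisors. For two finite tuples $x$ and $y$, define
\begin{align*}
E(x;y)=\prod_P\mathbb{E}\Bigg[\prod_i\Big(1-\frac{X_P\,x_i^{\deg P}}{|P|^{1/2}}\Big)^{-1}\prod_j\Big(1-\frac{\overline{X}_P\,y_j^{\deg P}}{|P|^{1/2}}\Big)^{-1}\Bigg].
\end{align*}
As $p$ is odd, the factor at $P$ is $1+\sum_{i,j}(x_iy_j)^{\deg P}/|P|+O(\rho^{3\deg P}|P|^{-3/2})$ when the variables are bounded by $\rho$, with $1\leq\rho<q^{1/6}$. Comparing with the zeta function $Z(z)=1/((1-z)(1-qz))$ of $\PP^1$ at $z=x_iy_j/q$, we see that
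\begin{align*}
A(x;y)=E(x;y)\prod_{i,j}(1-x_iy_j)
\end{align*}
is holomorphic on the polydisc of radius $q^{1/6}$.

\begin{theorem}\label{shifted}
Let $r\geq1$ and $0\leq k\leq r$. Uniformly for $|u_1|=\dots=|u_r|=1$,
\begin{align*}
\Big\langle(\det\Theta_\varphi)^{-k}\prod_{i=1}^r\det(1-u_i\Theta_\varphi)\Big\rangle
&=\sum_{\substack{J\subseteq\{1,\dots,r\}\\ \#J\equiv k\bmod p}}E\big((u_i)_{i\notin J};(u_j^{-1})_{j\in J}\big)\prod_{j\in J}u_j^N\\
&\qquad+O\Big(\big(2^{120r}q^{-1/(640pr)}\big)^n\Big).
\end{align*}
The poles of the terms on the right cancel, and their sum is extended by continuity.
\end{theorem}

This is the main term given by the recipe of \cite{CFKRS}. The congruence on $\#J$ comes from the next lemma.

\subsection{Root numbers and short character sums}

\begin{lemma}\label{root}
For every $\varphi\in\Ord_n(\F_q)$, we have $(\det\Theta_\varphi)^p=1$.
\end{lemma}

\begin{proof}
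As $N$ is even, $\det\Theta_\varphi$ is the root number of the id\`ele class character $\chi=\chi_\varphi$, which is a product of local constants. At an unramified place, the local constant is a value of $\chi$. At a pole $P$ the conductor is $P^2$, and the constant is a Gauss sum $|P|^{-1}\sum_x\chi^{-1}(\gamma x)\psi_P(\gamma x)$ over the units modulo $P^2$, for an additive character $\psi_P$ and a suitable $\gamma$. The sum over a coset of $1+P$ vanishes for all cosets but one, on which the summand is constant. All the characters involved have order $p$.
\end{proof}

\begin{lemma}\label{short}
We have $\#\Ord_n(\F_q)\asymp q^{2n}$. If $D_1$ and $D_2$ are effective divisors of total degree $d$, then
\begin{align*}
\big\langle\chi_\varphi(D_1)\overline{\chi_\varphi(D_2)}\big\rangle=\mathbb E\big[X(D_1)\overline{X(D_2)}\big]+O(q^{d-n/4}).
\end{align*}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the support of $D_1+D_2$. For a reduced effective divisor $H$ disjoint from $\Sigma$, let $T_H$ be the sum of $\chi_\varphi(D_1)\overline{\chi_\varphi(D_2)}$ over $\varphi\in H^0(\PP^1,\calO_{\PP^1}(H))$. By inclusion and exclusion, the generating series of the sums over $\Ord_n(\F_q)$ is
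\begin{align*}
G(z)=\sum_HT_H\,z^{\deg H}\prod_{P\notin\Sigma\cup H}(1-z^{\deg P}).
\end{align*}

If $D_1\not\equiv D_2\pmod p$, then $T_H=0$ for $\deg H\geq d$, because $\varphi$ can then take arbitrary values on $\Sigma$. Hence $G$ is holomorphic and $O(q^{d})$ on the disc $|z|\leq q^{-7/4}$.

If $D_1\equiv D_2\pmod p$, then $T_H=q^{\deg H+1}$ and $G(z)=q\prod_{P\notin\Sigma}(1+(|P|-1)z^{\deg P})$. For $\Sigma=\emptyset$, this is $Z(qz)$ multiplied by a function which is holomorphic for $|z|<q^{-3/2}$ and non-zero at $q^{-2}$. Removing the factor at $P$ multiplies the residue at $q^{-2}$ by the probability that $X_P\neq0$, and it multiplies the bound on the circle $|z|=q^{-7/4}$ by at most two. Both claims now follow from Cauchy's formula on this circle.
\end{proof}

\subsection{Computing the main term}
We follow Sawin \cite{Sawin} in decomposing the moment into irreducible characters $s_\lambda$ of $\GL_N$.

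\begin{proof}[Proof of Theorem \ref{shifted}]
Let $\Delta(u)=\prod_{i<j}(u_i-u_j)$, and for $e\in\Z^r$ let $S_e(u)=\det(u_i^{e_j})/\Delta(u)$. This is zero or, up to sign, a character of $\GL_r$, so it is bounded on the unit torus by a polynomial in the $|e_j|$. The dual Cauchy identity states that
\begin{align}\label{cauchy}
\prod_{i=1}^r\det(1-u_i\Theta)=\sum_{r\geq\lambda_1\geq\dots\geq\lambda_N\geq0}(-1)^{|\lambda|}s_\lambda(\Theta)S_{e(\lambda)}(u),\qquad e(\lambda)_j=\lambda'_j+r-j .
\end{align}
There are $O(n^r)$ terms. Set $m_\lambda=(-1)^{|\lambda|}\langle(\det\Theta_\varphi)^{-k}s_\lambda(\Theta_\varphi)\rangle$. We call $\lambda$ \textbf{short} if $l(\lambda-k)\leq n/(20r)$, where $k$ is subtracted from every entry.

The sheaf $V_{\lambda-k}$ is pure. If $\lambda$ is not short, the trace formula, Deligne's bound \cite[Th\'eor\`eme 3.3.1]{Deligne}, Theorem \ref{mainvan} and Proposition \ref{betti} give
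\begin{align*}
m_\lambda\ll2^{118rn}q^{-\nu(l(\lambda-k))/2}\ll2^{118rn}q^{-n/(640pr)} .
\end{align*}
These terms are absorbed in the error.

If $\lambda$ is short, all but $n/(20r)$ of its entries are equal to a unique $c\in[0,r]$ with $c\equiv k\pmod p$. Fix $c$, and write $y_j=u_j^{-1}$ for $j\leq c$ and $x_i=u_i$ for $i>c$. By Lemma \ref{root},
\begin{align}\label{swap}
\Delta(u)(\det\Theta_\varphi)^{-k}\prod_{i=1}^r\det(1-u_i\Theta_\varphi)
=\prod_{j\leq c}u_j^{N+r-1}\cdot\delta(x;y)\prod_{i>c}\det(1-x_i\Theta_\varphi)\prod_{j\leq c}\det(1-y_j\Theta_\varphi^{-1}),
\end{align}
where $\delta(x;y)=\Delta(x)\Delta(-y)\prod_{i,j}(1-x_iy_j)$. By \eqref{cauchy}, $m_\lambda$ is the coefficient of $u^{e(\lambda)}$ in the average of \eqref{swap}. Let $\gamma_e$ be the coefficient of $u^e$ in $\prod_{j\leq c}u_j^{N+r-1}\cdot\delta(x;y)E(x;y)$, expanded as a power series in $x$ and $y$. The corresponding monomial in $x$ and $y$ has degree
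\begin{align*}
d(e)=\sum_{j\leq c}(N+r-1-e_j)+\sum_{i>c}e_i ,
\end{align*}
and $d(e(\lambda))\leq n/20+O(1)$. Now, $\det(1-x\Theta_\varphi)=\sum_D\chi_\varphi(D)(xq^{-1/2})^{\deg D}$, and replacing $\Theta_\varphi$ by its inverse conjugates $\chi_\varphi$. There are $O(q^d)$ tuples of divisors with prescribed degrees adding up to $d$, so Lemma \ref{short} gives
\begin{align*}
m_\lambda=\gamma_{e(\lambda)}+O\big(q^{3d(e(\lambda))/2-n/4}\big)=\gamma_{e(\lambda)}+O(q^{-n/8}).
\end{align*}

The function $\delta E=\Delta(x)\Delta(-y)A$ is holomorphic on the polydisc of radius $q^{1/6}$, so $\gamma_e\ll q^{-d(e)/7}$. It is also antisymmetric in $x$ and in $y$. Summing over the choices of the variables that are inverted, we obtain
\begin{align}\label{level}
\sum_{\#J=c}E\big((u_i)_{i\notin J};(u_j^{-1})_{j\in J}\big)\prod_{j\in J}u_j^N=\sum_e\gamma_eS_e(u),
\end{align}
where $e$ ranges over the tuples with $N+r-1\geq e_1>\dots>e_c$ and $e_{c+1}>\dots>e_r\geq0$. The right-hand side converges uniformly on the unit torus, which shows that the poles cancel. For large $n$, every such $e$ with $d(e)\leq n/(20r)$ is $e(\lambda)$ for a short $\lambda$ with this value of $c$. The other tuples contribute $O(n^{O(1)}q^{-n/(140r)})$. Summing over $c$ finishes the proof.
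\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $|L(\tfrac12,\varphi)|^{2k}=(\det\Theta_\varphi)^{-k}\det(1-\Theta_\varphi)^{2k}$, so we apply Theorem \ref{shifted} with $r=2k$ and $u_i=1$. We define $Q_k(N)$ to be the resulting main term.

Index the sum in \eqref{level} by monomials in $x$ and $y$, so that $\gamma_e$ does not depend on $N$. By Weyl's dimension formula, $S_e(1,\dots,1)=\prod_{i<j}(e_i-e_j)/(j-i)$ is then a polynomial in $N$ of degree $c(2k-c)$. Hence $Q_k$ is a polynomial of degree at most $k^2$, and only $c=k$ contributes to the coefficient of $N^{k^2}$. The factors with $i\leq k<j$ contribute $\prod_{j=0}^{k-1}j!/(j+k)!$ to this coefficient. The remaining factors, summed against $\gamma_e$, give $A(1,\dots,1;1,\dots,1)$. The leading coefficient of $Q_k$ is therefore
\begin{align*}
\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}\cdot\Big(1-\frac1q\Big)^{-k^2}\prod_P\Big(1-\frac1{|P|}\Big)^{k^2}\,\mathbb E\Big[\big|1-X_P|P|^{-1/2}\big|^{-2k}\Big],
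\end{align*}
which is positive and has the form predicted by Keating and Snaith.
\end{proof}

\begin{thebibliography}{MPPRW}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BDFL]{BDFL} A.~Bucur, C.~David, B.~Feigon and M.~Lal\'in, \emph{Statistics for ordinary Artin--Schreier covers and other $p$-rank strata}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[BDPW]{BDPW} J.~Bergstr\"om, A.~Diaconu, D.~Petersen and C.~Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.

\bibitem[Bra]{Braden} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003).

\bibitem[CFKRS]{CFKRS} J.~B.~Conrey, D.~W.~Farmer, J.~P.~Keating, M.~O.~Rubinstein and N.~C.~Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. \textbf{91} (2005).

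\bibitem[Del]{Deligne} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[EP]{EP} A.~Entin and N.~Pirani, \emph{Local statistics for zeros of Artin--Schreier $L$-functions}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem[ES]{ES} J.~Ellenberg and M.~Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, arXiv:2601.01242.

\bibitem[ETW]{ETW} J.~Ellenberg, T.~Tran and C.~Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

\bibitem[EVW]{EVW} J.~Ellenberg, A.~Venkatesh and C.~Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. \textbf{183} (2016).

\bibitem[FJL]{FJL} A.~Florea, E.~Jones and M.~Lal\'in, \emph{Moments of Artin--Schreier $L$-functions}, arXiv:2306.16487.

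\bibitem[Kat90]{KatzESDE} N.~M.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies \textbf{124}, Princeton, 1990.

\bibitem[Kat01]{KatzBetti} N.~M.~Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. \textbf{7} (2001).

\bibitem[KS]{KS} J.~P.~Keating and N.~C.~Snaith, \emph{Random matrix theory and $\zeta(1/2+it)$}, Comm. Math. Phys. \textbf{214} (2000).

\bibitem[Lau]{Laumon} G.~Laumon, \emph{Semi-continuit\'e du conducteur de Swan (d'apr\`es P.~Deligne)}, Ast\'erisque \textbf{82--83} (1981).

\bibitem[Ma]{Ma} Z.~Y.~Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\F_q[t]$}, arXiv:2606.26440.

\bibitem[MPPRW]{MPPRW} J.~Miller, P.~Patzt, D.~Petersen and O.~Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem[PRV]{PRV} K.~R.~Parthasarathy, R.~Ranga Rao and V.~S.~Varadarajan, \emph{Representations of complex semi-simple Lie groups and Lie algebras}, Ann. of Math. \textbf{85} (1967).

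\bibitem[Ric]{Richarz} T.~Richarz, \emph{Spaces with $\Gm$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. \textbf{28} (2019).

\bibitem[RW]{RW} O.~Randal-Williams, \emph{Homology of Hurwitz spaces and the Cohen--Lenstra heuristic for function fields}, S\'eminaire Bourbaki, Ast\'erisque \textbf{422} (2020).

\bibitem[Saw]{Sawin} W.~Sawin, \emph{A representation theory approach to integral moments of $L$-functions over function fields}, Algebra Number Theory \textbf{14} (2020).

\bibitem[SGA7]{SGA7} P.~Deligne and N.~M.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. \textbf{340}, Springer, 1973.

\bibitem[SOS]{SOS} T.~Sekiguchi, F.~Oort and N.~Suwa, \emph{On the deformation of Artin--Schreier to Kummer}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).

\end{thebibliography}

\end{document}
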